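# A (5/4+ε)-approximation for vertex-connectivity augmentation on the cycle, and (3/2+ε) for all 2-connected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a 2-connected graph and a set of links, we want to add as few links as possible to make the graph 3-connected. When the graph is a cycle, Gálvez, Sanhueza-Matamala and Soto gave a 1.8704-approximation. We improve this ratio to 5/4+ε. For arbitrary 2-connected graphs, where the best known ratio was 2, we obtain 3/2+ε. Both algorithms are deterministic and combinatorial.

## 1. Introduction

Throughout, "k-connected" means k-vertex-connected. An instance of *vertex-connectivity augmentation* (VCA) consists of a 2-connected graph $G$ on $n\ge4$ vertices and a set $S$ of extra edges, called *links*, such that $G+S$ is 3-connected. The task is to find a smallest $F\subseteq S$ such that $G+F$ is 3-connected. We write OPT for its size. In *cycle VCA*, $G$ is the cycle $C_n$.

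### Previous results

To my knowledge, the best previous ratios are those below. All four problems have unit costs.

| Problem | Previous ratio | This paper |
|---|---|---|
| Cycle VCA | 1.8704 (Gálvez, Sanhueza-Matamala, Soto [1]) | **5/4+ε** |
| VCA on any 2-connected graph | 2 (Auletta, Dinitz, Nutov, Parente [2]) | **3/2+ε** |
| Making a connected graph 2-connected | 1.8596 (Hyatt-Denesik, Jabal Ameli, Sanità [3]) | **3/2+ε** |
| Leaf-to-leaf cactus augmentation | 1.29 (Cecchetto, Traub, Zenklusen [4]) | **5/4+ε** |

Cycle VCA is APX-hard, and it was proposed in [1] as a first step towards general VCA. For increasing *edge*-connectivity by one, ratios 1.393 for unit costs [5] and 3/2+ε for general costs [6] are known. They do not apply to VCA, because a cycle with chords can be 3-edge-connected without being 3-connected.

### New results

**Theorem 1.** For every $\varepsilon>0$, cycle VCA has a deterministic $(5/4+\varepsilon)$-approximation algorithm with running time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$. Its output also has size at most $\mathrm{OPT}+(1/8+\varepsilon)n$.

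**Theorem 2.** For every $\varepsilon>0$, VCA on arbitrary 2-connected graphs has a deterministic $(3/2+\varepsilon)$-approximation algorithm with running time $n^{O(1+1/\varepsilon)}$.

**Corollary 3.** For every fixed $\varepsilon>0$, there are polynomial-time algorithms with

- (a) ratio $3/2+\varepsilon$ for making a connected graph 2-connected with the fewest links;
- (b) ratio $5/4+\varepsilon$ for leaf-to-leaf cactus augmentation (defined in Section 5). This includes making a cycle 3-edge-connected, and leaf-to-leaf tree augmentation.

### Methods and credit

For Theorem 1 we spend $\varepsilon n$ links to split the instance into clusters of constant size that interact only through an edge-cover constraint (Section 3). Reducing to small pieces joined by cross-links is an idea from edge-connectivity augmentation [7, 8, 5]. Our reduction is different and uses no linear program.

The main new step is the algorithm for the reduced problem (Section 2). It is a local search that maintains several solutions at once, with a potential that rewards them for differing from each other.

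Theorem 2 uses the local search scheme of Traub and Zenklusen [9, 6]: directed solutions, sets for which an arc is responsible, and their potential function. What is new is a decomposition lemma for 2-vertex cuts. Its proof uses standard uncrossing (see [10]) and views a solution as a connected graph on links, in the spirit of [1, 11, 12].

The proofs rely only on Menger's theorem and on polynomial-time maximum matching. Notation is local to each section.

## 2. Edge covers with local costs

Let $(U,E)$ be a graph without isolated vertices. Let $U$ be partitioned into possibly empty sets $U_1,\dots,U_r$ of size at most $b$. For each $j$ we are given a table
$$g_j:2^{U_j}\to\{0,1,\dots,W\}\cup\{\infty\},\qquad g_j(U_j)<\infty .$$
For $A\subseteq U$, let $\nu(A)$ be the size of a maximum matching in the subgraph induced by $A$. Define
$$\mathrm{cost}(A)=\sum_j g_j(A\cap U_j)+|A|-\nu(A).$$

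The term $|A|-\nu(A)$ is the least number of edges of $E$ needed to cover $A$. It is attained by a maximum matching inside $A$ together with one edge for each unmatched vertex of $A$. Conversely, given any cover, take a maximal matching $M$ among its edges inside $A$. The other $|A|-2|M|$ vertices of $A$ need distinct further edges, so the cover has at least $|A|-|M|$ edges.

**Proposition 4.** For every integer $k\ge1$, one can find in time $2^b\,\mathrm{poly}(|U|,r,W,k)$ a set $A\subseteq U$ with
$$\mathrm{cost}(A)\le\min_{B\subseteq U}\mathrm{cost}(B)+\Big(1+\frac1k\Big)\frac{|U|}{8}.$$

Put
$$f(A)=|A|-2\nu(A),\qquad c(A)=\sum_j g_j(A\cap U_j)+\frac{|A|}2 .$$
Then $\mathrm{cost}=c+f/2$, and $c$ is a sum of terms that each depend on one part $U_j$. Writing $\triangle$ for symmetric difference, we have
$$f(A)=\min\{\,|A\triangle V(M)| : M\text{ is a matching of }(U,E)\,\}.\tag{1}$$
This holds because deleting from $M$ an edge that is not contained in $A$ does not increase $|A\triangle V(M)|$.

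**Lemma 5.** Let $A,B\subseteq U$, and let $A^j=(A\setminus U_j)\cup(B\cap U_j)$. Then
$$\sum_j\big(f(A^j)-f(A)\big)\le|A\triangle B|+2\big(f(B)-f(A)\big).$$

*Proof.* Let $M$ and $M'$ attain (1) for $A$ and $B$. Put
$$D=A\triangle V(M),\quad D'=B\triangle V(M'),\quad Z=A\triangle B,\quad Z_j=Z\cap U_j.$$
The path components of $M\triangle M'$ are vertex-disjoint, and their ends form the set
$$V(M)\triangle V(M')=D\triangle D'\triangle Z.$$
Switching $M$ along some of these paths gives a matching, and changes $V(M)$ exactly at their ends. By the optimality of $M$, no path has both ends in $D$.

Each vertex of $D\setminus(Z\cup D')$ is an end of a path. The other end is outside $D$, so it lies in $Z\setminus D$ or in $D'\setminus D$. Let $p_j$ be the number of paths from $D\setminus(Z\cup D')$ to $Z_j\setminus D$. Then
$$\sum_j p_j\ \ge\ |D\setminus(Z\cup D')|-|D'\setminus D|\ \ge\ |D|-|D\cap Z|-|D'|.\tag{2}$$

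The set $A^j\triangle V(M)=D\triangle Z_j$ contains both ends of each of the $p_j$ paths. Switching along these paths therefore gives
$$f(A^j)\le|D|+|Z_j|-2|D\cap Z_j|-2p_j .$$
Subtract $f(A)=|D|$, sum over $j$, and apply (2). The resulting bound is $|Z|-2|D|+2|D'|$, as claimed. ∎

*Proof of Proposition 4.* Maintain $k+1$ sets $A_0,\dots,A_k$, all initially equal to $U$, and the potential
$$\Psi=\sum_{i=0}^k\Big(c(A_i)+\frac14f(A_i)\Big)-\frac1{4k}\sum_{h<i}|A_h\triangle A_i| .$$
A *move* picks $i$ and $j$ and replaces $A_i\cap U_j$ by any subset of $U_j$. Perform moves that strictly decrease $\Psi$ until none exists. Then return the $A_i$ of least cost.

The potential stays finite, and $4k\Psi$ is an integer of absolute value at most $\mathrm{poly}(|U|,r,W,k)$. Each iteration examines at most $(k+1)r2^b$ moves, using one matching computation for each. This gives the running time.

Let $B$ minimize the cost, and consider the final sets. Fix $i$. For each $j$, the move that replaces $A_i\cap U_j$ by $B\cap U_j$ does not decrease $\Psi$. Sum these inequalities over $j$. Both $c$ and the Hamming distances are additive over the parts, so Lemma 5 gives
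$$0\le \mathrm{cost}(B)-\mathrm{cost}(A_i)+\frac14|A_i\triangle B|-\frac1{4k}\sum_{h\ne i}\big(|A_h\triangle B|-|A_h\triangle A_i|\big).$$
Now sum over $i$. All distances to $B$ cancel, leaving
$$\sum_{i=0}^k\big(\mathrm{cost}(A_i)-\mathrm{cost}(B)\big)\le\frac1{2k}\sum_{h<i}|A_h\triangle A_i| .$$
A vertex lying in exactly $a$ of the sets contributes $a(k+1-a)\le(k+1)^2/4$ to the last sum. Dividing by $k+1$ proves the proposition. ∎

## 3. The cycle

Number the vertices of $C_n$ as $1,\dots,n$. A *chord* is a pair of non-adjacent vertices. Deleting its ends leaves two paths, its *sides*. A chord *crosses* another if it has one end on each side of it. Thus $C_n+L$ is 3-connected exactly when every chord is crossed by a member of $L$.

We prove a slightly more general statement than Theorem 1, in which some chords are given for free.

**Theorem 6.** Let $S_0$ and $S$ be sets of chords such that $S_0\cup S$ crosses every chord. Let OPT be the least size of a set $F\subseteq S$ such that $S_0\cup F$ crosses every chord. Let $\lambda$ be the number of vertices incident with $S$. For every integer $k\ge3$, one can find such a set $F$ with
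$$|F|\le\mathrm{OPT}+\frac\lambda8+\frac{29n}k$$
in time $2^{\mathrm{poly}(k)}n^{O(1)}$.

To deduce Theorem 1, take $S_0=\emptyset$. Every vertex needs an incident link, so $\lambda\le n\le2\,\mathrm{OPT}$. The ratio is then at most $5/4+58/k$, and any $k\ge 58/\varepsilon$ gives both bounds of Theorem 1.

In this section, "link" means a member of $S$. If $n\le2k$ we use exhaustive search, so assume $n>2k$.

### 3.1 Local chords suffice

Split $1,\dots,n$ into $m=\lceil n/k\rceil$ intervals of at most $k$ vertices, called *blocks*. Then $3\le m\le2n/k$. Number the blocks in order and regard them as the corners of a convex $m$-gon.

Two distinct blocks are *joined* if some member of $S_0\cup S$ has an end in each. Let $\Gamma$ consist of the boundary edges of the $m$-gon and all joined pairs that are crossed by no joined pair. No joined pair crosses a member of $\Gamma$. In particular, the members of $\Gamma$ are pairwise non-crossing.

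Let $pq$ be a chord with $p$ in block $P$ and $q$ in block $Q$. Call it *local* if $P=Q$ or $PQ\in\Gamma$. We will use the following fact.

> (∗) Every link that crosses a local chord $pq$ has an end in $P\cup Q$.

If $P=Q$, this holds because $C_n-P$ lies on one side of $pq$. Otherwise, a link violating (∗) would give a joined pair crossing $PQ$.

**Lemma 7.** If $S_0\cup F$ crosses all local chords, one can add at most $10m$ links to $F$, in polynomial time, so that $S_0\cup F$ crosses every chord.

*Proof.* **Step 1.** For each block that is joined to some other block, take two members of $S_0\cup S$: one to the lowest block joined to it and one to the highest. Add those that are links to $F$. This uses at most $2m$ links.

Suppose a pair of blocks $P<Q$ is crossed by a joined pair. Then some block strictly between $P$ and $Q$ is joined to a block below $P$ or above $Q$. One of the two members taken for that block crosses all chords between $P$ and $Q$.

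Call a chord *open* if $S_0\cup F$ does not cross it after Step 1. A joined pair either lies in $\Gamma$ or is crossed by a joined pair. Hence the ends of an open chord lie in distinct, non-adjacent blocks that are not joined.

We claim that there are at most four open chords between two such blocks $P,Q$. Suppose $pq$ and $p'q'$ are open, with $p,p'\in P$, $q,q'\in Q$ and $p'\ge p+2$. The chord $pp'$ is local, so it is crossed by some $xy\in S_0\cup F$ with $p<x<p'$ and $y\notin[p,p']$. Since $P$ and $Q$ are not joined, $y\notin Q$. Going around the cycle, there are two cases:

- If $y$ lies after $p'$ and before $Q$, then $xy$ crosses $p'q'$.
- If $y$ lies after $Q$ and before $p$, then $xy$ crosses $pq$.

Both are contradictions. So the open chords between $P$ and $Q$ have at most two distinct ends in $P$, and likewise in $Q$. This proves the claim.

An $m$-gon has at most $m-3$ pairwise non-crossing diagonals. Therefore every non-crossing family of open chords has at most $4m$ members.

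**Step 2.** While some chord is uncrossed, pick an uncrossed chord $ab$, with $a<b$, that maximizes $b-a$. Add a link crossing it. The picked chords are distinct and open.

Suppose two picked chords $ab$ and $cd$ cross, with $a<c<b<d$. Both were uncrossed when the first of them was picked. Any chord from the open interval $(a,d)$ to the complement of $[a,d]$ crosses $ab$ or $cd$. So if $ad$ were a chord, it would also have been uncrossed at that time, contradicting maximality. Hence $ad$ is not a chord, which means $a=1$ and $d=n$.

Thus the picked chords avoiding vertex 1 are pairwise non-crossing. So are those containing vertex 1, since they share an end. Step 2 therefore adds at most $8m$ links. ∎

### 3.2 Clusters

Put $t=k^2$. The diagonals in $\Gamma$ divide the $m$-gon into *faces*. Two joined blocks always lie on a common face, since the pair crosses no member of $\Gamma$.

Call a face *big* if it has at least $t+2$ corners. The sum over all faces of (number of corners $-\,2$) is $m-2$. So there are at most $m/t$ big faces.

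Triangulate each big face arbitrarily. Call the resulting triangles, and the faces that are not big, *cells*. Each cell has at most $t+1$ corners. The cells form a tree, in which two cells are adjacent if they share a diagonal. This tree has fewer than $m$ nodes and maximum degree at most $t+1$.

Root the tree. Repeatedly take a lowest node whose remaining subtree has at least $t$ nodes, and detach that subtree. It has at most $1+(t+1)(t-1)=t^2$ nodes. Together with the final remainder, this splits the tree into *parts* of at most $t^2$ cells each, by deleting at most $m/t$ tree edges.

*Mark* the following blocks:

- both ends of each diagonal that corresponds to a deleted tree edge;
- the lowest and the highest corner of each big face.

At most $4m/t$ blocks are marked.

The cells around a block form a path in the tree, and the edges of this path correspond to the diagonals at that block. Hence all cells around an unmarked block belong to one part. The *cluster* of a part is the union of the unmarked blocks that are corners of its cells. The clusters partition the vertices of the unmarked blocks. The corners of the cells of one part, marked or not, contain at most $kt^2(t+1)=O(k^7)$ vertices in total.

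**Lemma 8.** Let $P$ be a block in a cluster $K$.

- (a) If $PQ\in\Gamma$, then $Q$ is marked or $Q\subseteq K$.
- (b) All blocks that are joined to $P$ and lie in clusters other than $K$ are corners of a single face.

*Proof.* In (a), $P$ and $Q$ are corners of a common cell, which gives the claim.

For (b), each such block shares a face with $P$. That face is big, because otherwise it would be a cell and the two blocks would be in the same cluster. It remains to show that $P$ lies on at most one big face.

Since $P$ is unmarked, each big face at $P$ has both a lower and a higher corner than $P$. The $\Gamma$-neighbours of $P$ cut the sequence $P+1,\dots,m,1,\dots,P-1$ into intervals that overlap only at their ends. There is one interval for each face at $P$, and it contains the other corners of that face. Only one interval contains the step from $m$ to $1$. So only one face at $P$ has both a lower and a higher corner. ∎

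Next we buy a set $H$ of links for the marked blocks. For each marked block $P$, put into $H$:

- all links with both ends in $P$;
- for each $v\in P$, the two links from $v$ to the path $C_n-P$ whose other ends come first and last on that path, if $v$ has any such link.

Since $k\ge3$,
$$|H|\le\frac{4m}{k^2}\left(\binom k2+2k\right)\le4m.$$

**Lemma 9.** Let $P$ be marked and $p\in P$. If a link with an end in $P$ crosses a chord $pq$, then $H$ crosses $pq$.

*Proof.* Let the link be $vu$, with $v\in P$. If $u\in P$, then $vu\in H$. Otherwise, walk from $p$ to $u$ along the side of $pq$ that contains $u$. The walk enters the path $C_n-P$ at one of its ends. Let $u'$ be the first vertex of the walk outside $P$ such that $vu'$ is a link. Then $vu'\in H$, and $u'$ is on the same side of $pq$ as $u$. ∎

### 3.3 Reduction to Proposition 4

A *demand* is a local chord that is not crossed by $S_0\cup H$. Let $pq$ be a demand with blocks $P,Q$. By (∗) and Lemma 9, every link crossing $pq$ has an end in an *unmarked* block among $P,Q$. Some link does cross $pq$, so at least one of $P,Q$ is unmarked. By Lemma 8(a), the unmarked ones lie in a single cluster $K$. We call $pq$ a *demand of $K$*.

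Each cluster has $O(k^{14})$ demands, and every link crossing a demand of $K$ has an end in $K$.

Call a link *shared* if its ends lie in two different clusters. Any other link with an end in $K$ is *private to $K$*. A link is private to at most one cluster.

**Lemma 10.** Two shared links $vu$ and $vu'$ with $v\in K$ cross the same demands of $K$.

*Proof.* Suppose $vu$ crosses a demand $pq$ of $K$, with blocks $P,Q$. Each of $P,Q$ is marked or contained in $K$, so $u,u'\notin P\cup Q$. If $P=Q$, then $u$ and $u'$ lie on the same side of $pq$.

Otherwise $PQ\in\Gamma$. By Lemma 8(b), applied to the block of $v$, the blocks of $u$ and $u'$ are corners of one face. They differ from $P$ and $Q$, so they lie on the same side of $PQ$. Again $u$ and $u'$ lie on the same side of $pq$. In both cases $vu'$ crosses $pq$. ∎

*Proof of Theorem 6.* Let $E$ be the set of shared links and $U$ the set of their ends, so $|U|\le\lambda$. Partition $U$ by the clusters.

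For $X\subseteq U\cap K$, consider the demands of $K$ that are crossed by no shared link with an end in $X$. Let $g_K(X)$ be the least number of links private to $K$ that cross all these demands, or $\infty$ if this is impossible. Feasibility of the instance gives $g_K(U\cap K)<\infty$. Each value is the optimum of a set-cover problem on $O(k^{14})$ elements. So all the tables, with optimal covers, can be computed in time $2^{\mathrm{poly}(k)}n^{O(1)}$ by dynamic programming over subsets.

An optimal solution $F^*$ crosses all demands. Let $B$ be the set of ends of its shared links. Then $F^*$ contains at least $|B|-\nu(B)$ shared links, and at least $g_K(B\cap K)$ links private to each $K$. Hence $\mathrm{cost}(B)\le\mathrm{OPT}$.

Proposition 4 now gives a set $A$ with $\mathrm{cost}(A)\le\mathrm{OPT}+(1+1/k)\lambda/8$. Take $|A|-\nu(A)$ shared links covering $A$. For each $K$, also take private links attaining $g_K(A\cap K)$. By Lemma 10, these $\mathrm{cost}(A)$ links cross all demands.

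After adding $H$, the chosen links together with $S_0$ cross all local chords. Complete the solution by Lemma 7. Its size is at most
$$\mathrm{OPT}+\frac\lambda8+\frac\lambda{8k}+4m+10m\ \le\ \mathrm{OPT}+\frac\lambda8+\frac{29n}k .$$
This proves Theorem 6, and with it Theorem 1. ∎

## 4. Arbitrary 2-connected graphs

Fix an integer $t\ge1$. We first try all sets of at most $t$ links, so we may assume $\mathrm{OPT}>t$. We may also assume that no link is an edge of $G=(V,E)$.

### 4.1 Roots and tight sets

We start by buying at most two links that create a subdivision of $K_4$. Take any link $ab$.

- Suppose $G-\{a,b\}$ is connected. Take two internally disjoint $a$–$b$ paths in $G$, and a shortest path between their interiors in $G-\{a,b\}$. Together with $ab$, they form a subdivision of $K_4$.
- Otherwise some link $cd$ joins two components of $G-\{a,b\}$. By 2-connectivity, $c$ has paths to $a$ and to $b$ that share only $c$, and so does $d$. Apart from $a$ and $b$, these paths stay in the components of $c$ and $d$ respectively. Together with $ab$ and $cd$, they form a subdivision of $K_4$.

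Add the bought links to $G$, and let $R$ consist of three branch vertices of the subdivision. No two vertices of $R$ can be separated by deleting two other vertices.

For $X\subseteq V$, let $N(X)$ be the set of neighbours of $X$ in $G$ that lie outside $X$. Put $X^+=X\cup N(X)$. Since $G$ is 2-connected,
$$|N(X)|\ge2\quad\text{for every nonempty }X\subseteq V\setminus R.\tag{3}$$
Call such a set $X$ *tight* if $|N(X)|=2$. A link *covers* $X$ if it has one end in $X$ and the other outside $X^+$. A link is *inside* $X$ if both its ends are in $X^+$. So a link with an end in $X$ either covers $X$ or is inside $X$.

The graph $G+F$ is 3-connected if and only if $F$ covers every tight set. Indeed, an uncovered tight set $X$ is separated by $N(X)$ from $R\setminus N(X)$. Conversely, if deleting two vertices disconnects $G+F$, then some component avoids $R$. That component is tight and uncovered.

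Discard all links that cover no tight set. The ends of each remaining link are non-adjacent in $G$, and can be separated in $G$ by deleting two vertices.

**Lemma 11.** Let $X$ and $Y$ be tight.

- (a) If $X\cap Y\ne\emptyset$, then $X\cap Y$ is tight and $(X\cap Y)^+=X^+\cap Y^+$.
- (b) If $X\cap Y^+\ne\emptyset$, then $X\cup Y$ is tight.
- (c) If some link is inside both $X$ and $Y$, then $X\cap Y\ne\emptyset$.
- (d) Suppose some link inside $Y$ covers $X$. Put $J=X\setminus Y^+$ and $W=X^+\setminus Y$. Then $J\ne X$ and $|W\setminus J|\le2$. If $J\ne\emptyset$, then $J$ is tight and $J^+=W$.

*Proof.* Let $T=(X^+\cap Y^+)\setminus(X\cap Y)$. Inclusion–exclusion gives $|T|+|N(X\cup Y)|=4$. By (3), $|T|\le2$, and $X\cup Y$ is tight whenever $|T|=2$.

If $X\cap Y\neq\emptyset$, then $N(X\cap Y)\subseteq T$, and (3) forces $N(X\cap Y)=T$ and $|T|=2$. If $X$ and $Y$ are disjoint and joined by an edge $xy$, then $T=\{x,y\}$. This proves (a) and (b).

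For (c), suppose $X$ and $Y$ are disjoint and the link $uv$ is inside both. Then $T=\{u,v\}$. Since $uv$ is not an edge, no edge joins $X$ to $Y$, and so $N(X)=N(Y)=\{u,v\}$. Now $G-\{u,v\}$ has a component in $X$, one in $Y$, and one meeting $R$. Each is adjacent to both $u$ and $v$. This gives three internally disjoint $u$–$v$ paths, which is impossible for the ends of a link.

For (d), let the link be $xy$, with $x\in X$ and $y\notin X^+$. Since $x\in Y^+$, we have $J\ne X$. Put $J'=Y\setminus X^+$ and $W'=Y^+\setminus X$. Then $J^+\subseteq W$ and $(J')^+\subseteq W'$. Moreover,
$$|W\setminus J|=2-|X^+\cap Y|+|X\cap Y^+| .$$
Adding the symmetric identity gives $|W\setminus J|+|W'\setminus J'|=4$.

If $J'\ne\emptyset$, then $|W'\setminus J'|\ge2$ by (3). If $J'=\emptyset$, then $y\in N(Y)$, so $y$ has a neighbour $y'\in Y$. As $y\notin X^+$, both $y$ and $y'$ lie in $W'$, and again $|W'\setminus J'|\ge2$. Hence $|W\setminus J|\le2$. The last assertion follows from (3) and $J^+\subseteq W$. ∎

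By (a), each vertex $v$ that lies in a tight set lies in a unique minimal one, denoted $I(v)$. By (a) and (c), each link $e$ that is inside a tight set is inside a unique minimal one, denoted $I(e)$. Links that are inside no tight set are called *top links*.

**Lemma 12.** Let the link $e$ be inside a tight set $Y$.

- (a) If $e$ covers $I(v)$ for a vertex $v$, then $v\in Y^+$.
- (b) If $e$ covers $I(e')$ for a link $e'$ that does not cover $Y$, then $e'$ is inside $Y$.

*Proof.* Apply Lemma 11(d) with $X=I(v)$ or $X=I(e')$, respectively.

(a) If $v\notin Y^+$, then $J$ is a smaller tight set containing $v$, a contradiction.

(b) Suppose $e'=uw$ with $u\notin Y^+$. Since $e'$ does not cover $Y$, we have $w\notin Y$. Hence $u,w\in W$. If $J\ne\emptyset$, then $e'$ is inside the smaller tight set $J$, a contradiction.

So $J=\emptyset$, which gives $X\subseteq Y^+$ and $W=\{u,w\}$. Then $u\in N(X)$, so $u$ has a neighbour $z\in X$. Since $u\notin Y^+$, we have $z\notin Y$, and therefore $z\in W$. Thus $z=w$ and $e'$ is an edge of $G$, again a contradiction. ∎

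### 4.2 Splitting a solution into small pieces

Call two links *tied* if, for every tight set $Y$ covered by neither, both or neither of them are inside $Y$. Any two top links are tied.

Also, **if $e$ covers $I(e')$, then $e$ and $e'$ are tied**. To see this, let $Y$ be a tight set covered by neither. If $e$ is inside $Y$, then so is $e'$, by Lemma 12(b). If $e'$ is inside $Y$, then $I(e')\subseteq Y$. So $e$ has an end in $Y$, and is therefore inside $Y$.

Call a set of links *coherent* if it is connected in the graph whose edges are the tied pairs.

**Lemma 13.** Let $O$ be a set of $q$ links that covers all tight sets. Then $O$ is a union of coherent sets $K_1,\dots,K_s$ with
$$|K_j|\le2t,\qquad s\le q/t+1,\qquad \sum_j|K_j|\le q+s.$$

*Proof.* We may assume $q\geq1$. We first show that $O$ is coherent. It suffices to show that every component $K$ of $O$ contains a top link.

Suppose $K$ contains none. Choose a maximal tight set $Y$ that is a union of sets $I(e')$ with $e'\in K$. Some $e\in O$ covers $Y$. It then covers one of the sets $I(e')$ forming $Y$, so $e\in K$. Since $e$ has an end in $Y$, the set $I(e)^+$ meets $Y$. By Lemma 11(b), $Y\cup I(e)$ is tight. It is strictly larger than $Y$, because $e$ is not inside $Y$. This contradicts the choice of $Y$.

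Now take a rooted spanning tree of $O$ in the graph of tied pairs. While the tree has at least $t$ edges, choose a lowest node $x$ whose subtree has at least $t$ edges. Each branch below $x$, including its edge to $x$, has at most $t$ edges. So some of these branches together have between $t$ and $2t-1$ edges. Output their nodes, including $x$, as a set $K_j$. Then delete these branches, keeping $x$. Finally, output the remaining tree.

The $s$ output subtrees partition the $q-1$ edges, and all but the last have at least $t$ edges. The three bounds follow. ∎

### 4.3 The algorithm

An *arc* is an oriented link. It *covers* a tight set $X$ if its head is in $X$ and its tail is outside $X^+$. A *directed cover* is a set $D$ of arcs that covers all tight sets. Its set of underlying links, $F(D)$, is a feasible solution.

**Ordering a directed cover.** For $i=1,2,\dots$, as long as some tight set avoids $v_1,\dots,v_{i-1}$, do the following. Choose a maximal such set $Y_i$ and an arc $a_i\in D$ covering it, and let $v_i$ be the head of $a_i$. The heads $v_i$ are distinct, and at the end every tight set contains one of them.

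Say that $a_i$ is *responsible* for the tight sets that contain $v_i$ but none of $v_1,\dots,v_{i-1}$. By Lemma 11(b) and maximality, each such set is contained in $Y_i$, so $a_i$ covers it. The chosen arcs therefore form a directed cover, and we discard all other arcs.

For a set $K$ of links, define
$$\mathrm{Drop}(K)=\{a_i: K\text{ covers every tight set for which }a_i\text{ is responsible}\}.$$
Give an arc $a\in D$ weight $w(a)=1/2$ if its reverse is also in $D$, and $w(a)=1$ otherwise. Then $w(D)=|F(D)|$.

**Algorithm.** Start with $D$ consisting of both orientations of all links.

1. Order $D$, discarding the arcs that are not chosen.
2. Look for a set $K$ of at most $2t$ links with $w(\mathrm{Drop}(K))>\frac32|K|$. If there is one, remove $\mathrm{Drop}(K)$ from $D$, add both orientations of every link of $K$, and go to step 1.
3. Otherwise, output $F(D)$ together with the links bought in Section 4.1.

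By the definition of Drop, $D$ is always a directed cover.

**Running time.** Consider the integer $\Phi=|D|+|F(D)|$, which is initially at most $3|S|$. Step 1 does not increase it. In step 2, the removal decreases it by at least $2w(\mathrm{Drop}(K))$, and the addition increases it by at most $3|K|$. So there are at most $3|S|$ exchanges.

Put $R_i=R\cup\{v_1,\dots,v_{i-1}\}$. To find $Y_i$, form for each vertex pair $Z$ the union of the components of $G-Z$ that avoid $R_i$, and take a largest such union. To compute Drop, note that $a_i\notin\mathrm{Drop}(K)$ exactly when, for some pair $Z$ not containing $v_i$, the component of $v_i$ in $(G+K)-Z$ avoids $R_i$. The total time is $n^{O(t)}$.

### 4.4 Analysis

**Lemma 14.** Let $D$ be an ordered directed cover. Let $K_1,\dots,K_s$ be coherent sets whose union covers all tight sets. Then all but at most $3s$ arcs of $D$ lie in $\mathrm{Drop}(K_1)\cup\dots\cup\mathrm{Drop}(K_s)$.

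*Proof.* For each arc $a_i$, choose a link $e_i$ in the union that covers $I(v_i)$. Assign $a_i$ to one of the sets $K_1,\dots,K_s$ containing $e_i$. Fix one of these sets, $K$. We show that at most three arcs assigned to $K$ lie outside $\mathrm{Drop}(K)$.

If there is such an arc, let $a_j$ be the one of largest index. Some tight set $Y$ contains $v_j$, avoids $v_1,\dots,v_{j-1}$, and is not covered by $K$. Since $I(v_j)\subseteq Y$, the link $e_j$ has an end in $Y$, and so it is inside $Y$. By coherence, every link of $K$ is inside $Y$.

Let $a_i$ with $i<j$ be assigned to $K$. Then $e_i$ is inside $Y$ and covers $I(v_i)$. Lemma 12(a) gives $v_i\in Y^+$, and hence $v_i\in N(Y)$. The heads are distinct and $|N(Y)|=2$, so there are at most two such indices $i$. ∎

*Proof of Theorem 2.* Let $D$ be the final directed cover. Let $O$ be a smallest set of links covering all tight sets, so $q=|O|\le\mathrm{OPT}$. Take $K_1,\dots,K_s$ from Lemma 13. Since the algorithm stopped, $w(\mathrm{Drop}(K_j))\le\frac32|K_j|$ for every $j$. By Lemma 14,
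$$|F(D)|=w(D)\le3s+\frac32\sum_j|K_j|\le\frac32q+\frac92s .$$
Including the at most two links bought at the start, and using $\mathrm{OPT}>t$, the output has size at most
$$\frac32\mathrm{OPT}+\frac92\Big(\frac{\mathrm{OPT}}t+1\Big)+2\ \le\ \Big(\frac32+\frac{11}t\Big)\mathrm{OPT}.$$
Take $t=\lceil11/\varepsilon\rceil$. ∎

## 5. Proof of Corollary 3

**(a)** Given a connected graph $G$ on at least three vertices, form $G'$ by adding a vertex adjacent to all others. Then $G'$ is 2-connected, and $G'+F$ is 3-connected exactly when $G+F$ is 2-connected. Apply Theorem 2.

**(b)** A *cactus* is a connected loopless multigraph in which every edge lies on exactly one cycle; cycles of length 2 are allowed. Its *leaves* are its vertices of degree 2. In leaf-to-leaf cactus augmentation, all links join leaves, and the goal is 3-edge-connectivity. Equivalently, some chosen link must cross each 2-edge cut. Tree instances are included by doubling every edge. If there are $\lambda$ leaves, then $\mathrm{OPT}\ge\lambda/2$.

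Suppose a vertex lies on exactly two cycles, both of length 2. The two corresponding cuts split the leaves in the same way, so we may contract one of the cycles. Repeat this as long as possible. The vertex–cycle incidence tree then has $\lambda$ leaves and no path of four nodes of degree 2. So it has $O(\lambda)$ edges. The cactus has the same number of edges, say $m$.

Write an Euler tour of the cactus as a cyclic sequence that alternates between visits to vertices and edges. Regard this sequence as the cycle $C_{2m}$. Each leaf is visited once, so the links become chords, with at most $\lambda$ ends in total. Let $S_0$ consist of:

- the chord between the two neighbours of each visit;
- the chord between any two visits to the same vertex.

The chords of the first kind cross exactly those chords that have a visit as an end. A chord between two cactus edges $e,e'$ is crossed by no chord of the second kind exactly when the two portions of the tour between $e$ and $e'$ are vertex-disjoint. This happens exactly when $\{e,e'\}$ is a 2-edge cut. In that case, a link crosses the chord if and only if it crosses the cut.

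The instance is therefore equivalent to an instance of Theorem 6 with $n=O(\lambda)$. We obtain a solution of size at most
$$\mathrm{OPT}+\lambda/8+O(\lambda/k)\le\big(5/4+O(1/k)\big)\mathrm{OPT}.$$
Taking $k$ large enough proves (b). ∎

## References

1. W. Gálvez, F. Sanhueza-Matamala, J. A. Soto. Approximation algorithms for vertex-connectivity augmentation on the cycle. WAOA 2021; arXiv:2111.02234.
2. V. Auletta, Y. Dinitz, Z. Nutov, D. Parente. A 2-approximation algorithm for finding an optimum 3-vertex-connected spanning subgraph. *J. Algorithms* 32 (1999).
3. D. Hyatt-Denesik, A. Jabal Ameli, L. Sanità. Finding almost tight witness trees. ICALP 2023; arXiv:2211.12431.
4. F. Cecchetto, V. Traub, R. Zenklusen. Better-than-4/3-approximations for leaf-to-leaf tree and connectivity augmentation. *Math. Programming* 207 (2024); arXiv:2204.06944.
5. F. Cecchetto, V. Traub, R. Zenklusen. Bridging the gap between tree and connectivity augmentation: unified and stronger approaches. STOC 2021.
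6. V. Traub, R. Zenklusen. A (1.5+ε)-approximation algorithm for weighted connectivity augmentation. STOC 2023; arXiv:2209.07860.
7. D. Adjiashvili. Beating approximation factor two for weighted tree augmentation with bounded costs. SODA 2017.
8. F. Grandoni, C. Kalaitzis, R. Zenklusen. Improved approximation for tree augmentation: saving by rewiring. STOC 2018; arXiv:1804.02242.
9. V. Traub, R. Zenklusen. Local search for weighted tree augmentation and Steiner tree. SODA 2022.
10. A. Frank, T. Jordán. Minimal edge-coverings of pairs of sets. *J. Combin. Theory Ser. B* 65 (1995).
11. M. Basavaraju, F. V. Fomin, P. Golovach, P. Misra, M. S. Ramanujan, S. Saurabh. Parameterized algorithms to preserve connectivity. ICALP 2014.
12. Z. Nutov. Parameterized algorithms for node connectivity augmentation problems. ESA 2024.
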